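# Pluriclosed flow on Fano manifolds and a converse to Hitchin's construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Fano manifold with a Kähler–Ricci soliton. We prove that the normalized pluriclosed flow, started at any pluriclosed metric in the anticanonical Aeppli class, converges to the soliton modulo automorphisms. In the Kähler–Einstein case it converges exponentially, without automorphisms. This settles Streets' conjecture for $\mathbb{CP}^2$, and its analogue for every $\mathbb{CP}^n$. As a consequence, every generalized Kähler structure on $\mathbb{CP}^2$ with nonzero Poisson tensor comes from Hitchin's Hamiltonian construction, and those with a given Poisson tensor form, after a choice of sign, a weakly contractible space.

## 1. Introduction

A Hermitian metric $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. Its Aeppli class is its class modulo the forms
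$$E\beta=-i\bar\partial\beta+i\partial\bar\beta,\qquad \beta\in\Omega^{1,0}.$$
Let $(M,I)$ be a Fano manifold of complex dimension $n$. The normalized pluriclosed flow of Streets and Tian is
$$\partial_t\omega=\omega-\rho,\qquad [\omega_0]=2\pi c_1(M),\tag{1}$$
where $\rho$ is the $(1,1)$-part of the Bismut–Ricci form. For Kähler initial data this is the Kähler–Ricci flow.

In his geometrization program for complex surfaces, Streets [S2] conjectured that on $\mathbb{CP}^2$ the flow always converges to a Fubini–Study metric. He pointed out that this would give a uniqueness theorem for generalized Kähler structures.

### Previous results

* For Kähler initial data, convergence to a soliton, when one exists, is due to Perelman (see [SeT]), Tian–Zhu [TZ2], Tian–Zhang–Zhang–Zhu [TZZZ] and Dervan–Székelyhidi [DS].
* Streets [S4] recently determined the maximal existence time of pluriclosed flow on all Kähler manifolds. In particular, (1) exists for all $t\ge0$. He proved convergence when $c_1<0$ and when $c_1=0$.
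* For $c_1>0$ and non-Kähler data, convergence was known only for special initial metrics, such as those near Fubini–Study (see [S2]). The strongest global result is due to Huang–Zhu [HZ], building on [ASU]. It treats torus-invariant generalized Kähler data of symplectic type on toric Fano manifolds.
* Apostolov–Fu–Streets–Ustinovskiy [AFSU, Conjecture 1.4] conjectured that deformation classes of generalized Kähler structures on a fixed holomorphic Poisson manifold are contractible. This is known when the Poisson tensor vanishes and on Calabi–Yau manifolds [AFSU, S4].

### New results

We assume no symmetry, smallness or generalized Kähler structure.

**Theorem A.** *Let $\omega_t$ be any solution of (1) on a Fano manifold.*

1. *There are Hermitian metrics $h_t$ on $K_M^{-1}$, with curvature forms $\Theta(h_t)$, and $(1,0)$-forms $\beta_t$ such that, for some $C,\delta>0$,*
$$\omega_t=\Theta(h_t)+E\beta_t,\qquad |\beta_t|_{g_t}+|\partial\beta_t|_{g_t}\le Ce^{-\delta t},\qquad C^{-1}\le h_t/\det g_t\le C.$$
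2. *If $M$ has a Kähler–Ricci soliton $\omega_S\in2\pi c_1$, there are automorphisms $A_t\in\operatorname{Aut}^0(M)$ with $A_t^*\omega_t\to\omega_S$ in $C^\infty$.*
3. *If $M$ is Kähler–Einstein, then $\omega_t$ converges exponentially in every $C^k$ to a Kähler–Einstein metric.*

If $b_2(M)=1$, every pluriclosed metric lies in $2\pi c_1$ after scaling. So part 3 covers all pluriclosed metrics on $\mathbb{CP}^n$.

A *generalized Kähler structure* $(g,I,J)$ is a bihermitian structure for which $d^c_I\omega_I=-d^c_J\omega_J$ is closed. The tensor $[I,J]g^{-1}$ defines an $I$-holomorphic Poisson bivector $\sigma$.

On a del Pezzo surface with $\sigma\ne0$, one has $J=\pm I$ along the connected curve $\{\sigma=0\}$. Replacing $(J,\sigma)$ by $(-J,-\sigma)$ if necessary, we may take the plus sign. Let $\mathcal B_\sigma$ be the space of such structures with $I,\sigma$ fixed and $[\omega_I]\in\mathbb R_{>0}\,c_1$. On $\mathbb{CP}^2$ this last condition is automatic.

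**Theorem B.** *Let $(M,I)$ be a Kähler–Einstein Fano manifold.*

1. *If $b_2(M)=1$, every generalized Kähler structure $(g,I,J)$ deforms through generalized Kähler structures to $(g_{KE},I,\pm I)$. Moreover, $J=\pm\Psi^*I$ for a diffeomorphism $\Psi$ isotopic to the identity.*
2. *If $n=2$ and $\sigma\neq0$, every element of $\mathcal B_\sigma$ arises from Hitchin's construction [Hi] with a time-dependent metric on $K_M^{-1}$. The space $\mathcal B_\sigma$ is weakly contractible, and in particular connected.*

### Outline

Hitchin [Hi] uses a Hermitian metric on $K_M^{-1}$ as a potential for non-Kähler metrics. He integrates its curvature along a Hamiltonian flow, obtains a symplectic form, and takes the $(1,1)$-part. After rescaling, these metrics tend to a Kähler metric as his parameter tends to $0$.

The flow (1) resembles this mechanism run backwards, with $e^{-t}$ as Hitchin's parameter. The form $\omega_t$ is again the $(1,1)$-part of a symplectic form, and the main task is to construct a suitable metric on $K_M^{-1}$. We do this in Sections 3–5, using a global Harnack inequality and a Hodge estimate, neither of which needs a bound on the curvature tensor. Sections 6 and 7 use the resulting potential to prove convergence. Section 8 identifies the reversed flow on surfaces with Hitchin's flow, and uses his construction to contract $\mathcal B_\sigma$.

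Throughout, $\omega_0$ ranges over a fixed $C^\infty$-compact set $\mathcal K$ of initial data. The constants $C,\delta>0$ may change from line to line and are uniform on $\mathcal K$.

## 2. Evolution equations

Let $\nabla$ be the $(1,0)$-part of the Chern connection, and set
$$T_{jk\bar l}=\partial_jg_{k\bar l}-\partial_kg_{j\bar l},\qquad \eta_j=g^{k\bar l}T_{jk\bar l},\qquad dV=\omega^n/n!.$$
Norms are full sums over indices in a unitary frame. The Lee form is $\theta=\eta+\bar\eta$, and $H=d^c\omega$ has Riemannian norm $|H|^2=6|T|^2$. Put
$$\Delta=g^{j\bar k}\partial_j\partial_{\bar k}=\tfrac12(\Delta_g-\theta^\sharp),\qquad \square=\partial_t-\Delta.$$
Fix a volume form $\Omega$ with $\hat\omega=-i\partial\bar\partial\log\Omega>0$.

We identify real $(1,1)$-forms with Hermitian matrices. For a $(1,0)$-form $\alpha$, define
$$(\bar\partial\alpha)_{k\bar p}=\partial_{\bar p}\alpha_k,\qquad(\tau\alpha)_{k\bar p}=\overline{T_{jp\bar k}}\,\alpha_j,\qquad D\alpha=\operatorname{tr}\bar\partial\alpha,$$
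$$(L\alpha)_j=\partial_jD\alpha-g^{k\bar l}\partial_{\bar l}(\partial\alpha)_{jk},\qquad e(\alpha)=|\nabla\alpha|^2+|\bar\partial\alpha+\tau\alpha|^2.$$
Then $E\alpha=\bar\partial\alpha+(\bar\partial\alpha)^*$ and $L\partial w=\partial\Delta w$. The adjoint of $\tau$ is $\gamma(A)_j=T_{jp\bar k}A_{k\bar p}$, and $\gamma(\omega)=\eta$. For real $q$ and complex $w$, integration by parts reads
$$\int (D\alpha)\,\bar w\,e^{-q}dV=\int\big(\langle\alpha,\partial q-\eta\rangle\bar w-\langle\alpha,\partial w\rangle\big)e^{-q}dV.\tag{2}$$

Pluriclosed metrics satisfy the standard identities [ST1, S1]
$$\rho=\hat\omega-i\partial\bar\partial\log(dV/\Omega)+E\eta=S-Q,\qquad D\eta=-\tfrac12|T|^2.$$
Here $S$ is the second Chern–Ricci form and $Q_{j\bar m}=T_{jp\bar k}\overline{T_{mp\bar k}}$. Since $L\alpha=\nabla_p\nabla_{\bar p}\alpha-\gamma(\bar\partial\alpha)$, Bochner's formula along (1) gives
$$\square|\alpha|^2=-|\alpha|^2-e(\alpha)+2\operatorname{Re}\langle\dot\alpha-L\alpha,\alpha\rangle.\tag{3}$$

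### Potentials

The following reduction is due to Streets [S1, S4]. Choose $\beta^0(0)$ with $\omega_0=\hat\omega+E\beta^0(0)$, and solve the ODEs
$$\dot\beta^0=\beta^0-\eta,\qquad \dot f^0=f^0+\log(dV/\Omega),\qquad f^0(0)=0.$$
Then $\omega=\hat\omega+i\partial\bar\partial f^0+E\beta^0$. The form $b=\partial\beta^0$ satisfies
$$T_{jk\bar l}=\partial_{\bar l}b_{jk},\qquad \square|b|^2\le-|T|^2;\tag{4}$$
see [S4, §2]. So $B(t)=\max|b|^2$ is nonincreasing. The symplectic form $F=\omega-ib+i\bar b$ is cohomologous to $\hat\omega$, and $F^n\ge\omega^n$. Hence $\operatorname{Vol}(g_t)\le C$.

A *potential at time $t$* is a form $\beta=\beta^0(t)+\partial w$ with $w$ complex valued. It satisfies
$$\omega=\hat\omega+i\partial\bar\partial f+E\beta,\qquad f=f^0-2\operatorname{Re}w+\text{const}.$$
We *evolve* a potential by solving $\square w=w+D\beta^0$. This gives
$$\dot\beta=\beta+L\beta,\qquad \square|\beta|^2=|\beta|^2-e(\beta),\qquad \dot f=f+\log\frac{dV}{\Omega}-\operatorname{tr}E\beta+c(t),\tag{5}$$
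where $c(t)$ depends on the normalization of $f$.

### The dilaton

Following [S3], solve $\square\phi=\frac12|T|^2$ with $\phi(0)=0$. By (4), $0\le\phi\le C_0:=B(0)/2$. Hence
$$\square(C_0-\phi)^2\le-2|\partial\phi|^2.\tag{6}$$
Define
$$dm=e^{-\phi}dV,\qquad \xi=\eta-\partial\phi,\qquad u=\log(dV/\Omega)-2\phi,\qquad\kappa=\hat\omega-i\partial\bar\partial u,$$
$$r=\tfrac12\big(R-\tfrac1{12}|H|^2+2\Delta_g\phi-|d\phi|^2\big).$$
Then $\rho=\kappa+E\xi$. The identities of [S4, §2], rescaled to the normalized flow, are
$$\square u=n-\operatorname{tr}\hat\omega,\qquad \dot u=n-\operatorname{tr}\kappa=n-r-|\xi|^2,\tag{7}$$
$$\frac d{dt}\int w\,dm=\int\big(\square w+(n-r)w\big)\,dm.\tag{8}$$

Differentiating the definition of $\eta$ gives $\dot\eta=\gamma(\rho)+L\eta-\partial D\eta$. Therefore
$$\dot\xi=L\xi+\gamma(\rho).\tag{9}$$
Also $\square\operatorname{tr}\kappa=\langle\rho-\omega,\rho-E\xi\rangle$. Subtracting (3) for $\xi$, we get
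$$\square r=-r+|\nabla\xi|^2+|\rho-\bar\partial\xi-\tau\xi|^2.\tag{10}$$
In particular $r\ge-C$, as in [S3].

Finally, for an evolving potential put $v=f+u$. This function plays the role of the Ricci potential:
$$\omega=\kappa+i\partial\bar\partial v+E\beta,\qquad \square v=v+2\phi+c(t).\tag{11}$$

## 3. Entropy and a global Harnack inequality

After pulling back by the flow of $\frac12\theta^\sharp$, equation (1) becomes the generalized Ricci flow $\dot g=g-\operatorname{Rc}+\frac14H^2$, and $\square$ becomes $\partial_t-\frac12\Delta_g$ [ST1].

Let $P_{s,t}$ be the solution operator of $\square w=0$. A *conjugate flow* is a family of probability measures with $\frac d{dt}\int w\,d\mu_t=\int\square w\,d\mu_t$. The *heat kernel based at $(x,t)$* is the conjugate flow defined by $\int w\,d\mu_s=(P_{s,t}w)(x)$. We call $\epsilon=t-s$ its *lag*.

Since $\dot g\ge g-\operatorname{Rc}$, heat kernels satisfy the logarithmic Sobolev inequality [HN]
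$$\operatorname{Ent}_{\mu_s}(w^2)\le2\min(\epsilon,1)\int|dw|^2d\mu_s.\tag{12}$$
It implies the Poincaré inequality with constant $\min(\epsilon,1)$, and Herbst's bound
$$\log\int e^wd\mu_s\le\int w\,d\mu_s+\tfrac\epsilon2\operatorname{Lip}(w)^2.$$
We also have Hamilton's gradient estimate. If $\square w=0$ and $0<w\le A$ on $[s,t]$, then
$$(t-s)|d\log w|^2\le2\log(A/w).\tag{13}$$
Indeed, $(t-s)|dw|^2/w-2w\log(A/w)$ is a subsolution by Bochner's formula. In particular, $\operatorname{Lip}(P_{s,t}w)\le C(t-s)^{-1/2}\sup|w|$.

For a smooth probability measure $\mu=e^{-q}dV$, set
$$\mathcal F=\tfrac12\int\big(R-\tfrac1{12}|H|^2+|dq|^2\big)d\mu=\int\big(r+|\partial(q-\phi)|^2\big)d\mu,$$
$$\mathcal N=\int q\,d\mu,\qquad\mathcal W=\mathcal F+\mathcal N,\qquad\mathcal T=\tfrac12\int|T|^2d\mu,\qquad\mathcal R=\operatorname{Rc}-\tfrac14H^2+\operatorname{Hess}q.$$
Then $\frac12\int\operatorname{tr}\mathcal R\,d\mu=\mathcal F-\mathcal T$, and $\mathcal N\le\log\operatorname{Vol}\le C$.

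Along a conjugate flow, (4) gives $\int_s^t\mathcal T\le B(s)/2$. The monotonicity formula of [OSW] and a direct differentiation give
$$\mathcal F'\ge\tfrac12\int|\mathcal R|^2d\mu-\mathcal F,\qquad\mathcal N'=n-\mathcal F+\mathcal T,\qquad\mathcal W'\ge\tfrac12\int|\mathcal R-g|^2d\mu-\mathcal T.\tag{14}$$

**Lemma 1.** *Every smooth probability measure, at any time, has $\mathcal W\ge-C$. If $\mu_t$ is a smooth conjugate flow on $[0,t^*)$ with $t^*\ge1$, then $|\mathcal F|+|\mathcal N|\le C$ on $[0,t^*-1]$, and*
$$\int_0^{t^*-1}\!\!\int\big(|\mathcal R-g|^2+|T|^2+|\partial\phi|^2\big)d\mu\,dt\le C.\tag{15}$$
*Moreover, $\mathcal N(\mu_{t^*-\epsilon})\ge-C+C\log\epsilon$ for $0<\epsilon\le1$.*

*Proof.* For the first claim, flow the measure back to time $0$, and use (14) and the logarithmic Sobolev inequality of $g_0$.

Next, (14) and Cauchy–Schwarz give
$$\mathcal F'\ge\mathcal F^2/n-(1+2\mathcal T/n)\mathcal F.$$
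So positivity of $\mathcal F$ persists. Integrating the resulting linear inequality for $1/\mathcal F$ gives $\mathcal F(\mu_t)\le C/\min(t^*-t,1)$.

Together with $\mathcal W\ge-C$ and $\mathcal N\le C$, this bounds $\mathcal F$ and $\mathcal N$ on $[0,t^*-1]$. Then (15) follows from (14), (4) and (6). The last claim follows by integrating $\mathcal N'\ge-\mathcal F$. ∎

**Proposition 2.** *If $s\ge1$ and $w\ge0$ solves $\square w=0$ on $[s,s+1]$, then*
$$\max w(s+1)\le C\min w(s+1).$$

*Proof.* We first show that, for $t\ge1$ and $0<\epsilon\le1$,
$$\operatorname{osc}P_{t,t+\epsilon}h\le C\epsilon^{-C}\operatorname{Lip}_{g_t}(h).\tag{16}$$
Assume $\operatorname{Lip}(h)=1$. Let $\mu$ be the heat kernel based at $(x,t+\epsilon)$, taken at time $t$, and let $a=\int h\,d\mu$. By the Poincaré inequality, $U_a=\{|h-a|\le2\}$ has $\mu(U_a)\ge3/4$. Jensen's inequality on $U_a$ and on its complement gives
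$$\mathcal N(\mu)\le\mu(U_a)\log\operatorname{Vol}(U_a)+C.$$
So $\operatorname{Vol}(U_a)\ge C^{-1}\epsilon^C$ by Lemma 1. As $x$ varies, $a$ fills an interval. Values of $a$ more than $4$ apart give disjoint sets $U_a$, and the total volume is bounded. This proves (16).

We may assume $w>0$. Put $y(t)=\operatorname{osc}\log w(t)$, which is nonincreasing. By (13),
$$\operatorname{Lip}(\log w(t+\epsilon))^2\le2y(t)/\epsilon.$$
Apply Jensen's inequality, Herbst's bound and (16) on the next time interval, of length $\epsilon/4$. This gives
$$y(t+\tfrac54\epsilon)\le C\epsilon^{-C}\sqrt{y(t)}+\tfrac14y(t)\le\tfrac12y(t)+C\epsilon^{-C}.$$
With $t_j=s+1/j$, we get $y(t_j)\le\frac12y(t_{j+1})+Cj^C$. Since $y(t_j)\le y(s)<\infty$, iteration gives $y(s+1)\le C\sum_j2^{-j}j^C$. ∎

## 4. Choosing a good potential

An evolving potential may grow exponentially, by (5). We show that changing it by $\partial$-exact forms removes this growth.

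Fix a heat kernel $\mu$ based at $(x,t^*)$, and let $\|\cdot\|$ be the norm of $L^2(\mu_t)$. Call $t\le t^*-1$ *good* if the inner integral in (15) is at most $\epsilon_0^2$.

**Lemma 3.** *There is a uniform $\epsilon_0\in(0,1)$ with the following property. At a good time, let $\alpha$ be a smooth $(1,0)$-form that is orthogonal in $L^2(\mu_t)$ to all $\partial$-exact forms and satisfies $\int e(\alpha)d\mu\le2\|\alpha\|^2$. Then $\|\alpha\|\le\|\partial\alpha\|$.*

*Proof.* We use a weighted Bochner formula. Since $\mathcal R-g$ is small only in $L^2$, we first truncate.

Suppose $\|\alpha\|=1>\|\partial\alpha\|$. Put $G^2=e(\alpha)+|\partial\alpha|^2$, so that $\|G\|^2\le3$. We have
$$(\partial\alpha)_{jp}=\nabla_j\alpha_p-\nabla_p\alpha_j+T_{jp\bar k}\alpha_k,\tag{17}$$
$$\partial_p|\alpha|^2=\bar\alpha_k\nabla_p\alpha_k+\alpha_k\overline{(\bar\partial\alpha+\tau\alpha)_{k\bar p}}-\bar\alpha_jT_{jp\bar k}\alpha_k.$$
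These imply $|d|\alpha||\le CG$ almost everywhere. By (12), there is a uniform $A_0\geq1$ with $\int_{|\alpha|\le A_0}|\alpha|^2d\mu\ge3/4$.

Fix a small $\epsilon_1>0$. By the pigeonhole principle, there is $A\in[A_0,A_1(\epsilon_1)]$ with
$$\int_{A<|\alpha|<2A}G^2d\mu\le\epsilon_1.$$
Let $\chi$ be a standard cutoff function of $|\alpha|/A$, equal to $1$ where $|\alpha|\le A$ and to $0$ where $|\alpha|\ge2A$. Then
$$|\alpha||d\chi|\le CG\,\mathbf 1_{A<|\alpha|<2A}.$$
On the support of $\chi$ we have $|\alpha|\le2A_1$ and $|\nabla\alpha|+|\bar\partial\alpha|\le CG+CA_1|T|$. Also $\|dq\|\le C$, because $\mathcal F\le C$, $r\ge-C$ and $\|\partial\phi\|\le1$.

Write $\approx$ for equality up to an error of at most $C\epsilon_1+C(\epsilon_1)\epsilon_0$. Put $\delta_{\bar k}=\nabla_{\bar k}-q_{\bar k}$. By (2), orthogonality means that
$$z:=\delta_{\bar k}\alpha_k=-\langle\alpha,\eta\rangle.$$
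Use (17), integrate by parts and commute derivatives:
$$\begin{aligned}
\int\chi\big(\tfrac12|\partial\alpha|^2-|\nabla\alpha|^2\big)d\mu
&\approx-\int\chi\,\nabla_j\alpha_k\overline{\nabla_k\alpha_j}\,d\mu
\approx\int\chi\,\bar\alpha_j\,\delta_{\bar k}\nabla_j\alpha_k\,d\mu\\
&=\int\chi\,\bar\alpha_j\big(\partial_jz+(R_{j\bar kk\bar m}+q_{j\bar m})\alpha_m\big)d\mu.
\end{aligned}$$
Here $R_{j\bar kl\bar m}$ is the Chern curvature. Since $\alpha\perp\partial(\chi z)$, the term containing $z$ equals $-\int z\,\bar\alpha_j\partial_j\chi\,d\mu\approx0$.

The Chern and Levi-Civita connections differ by a tensor linear in $T$. Hence
$$R_{j\bar kk\bar m}+q_{j\bar m}=\mathcal R_{j\bar m}+(\text{contractions of first covariant derivatives of }T,\bar T)+O(|T|^2+|T||dq|).$$
Integrate the derivatives of $T$ by parts. The total contribution of the terms other than $\mathcal R$ is then at most
$$C(A_1)\int|T|\,(G+|T|+|dq|)\,d\mu\le C(\epsilon_1)\epsilon_0.$$
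Since $\|\mathcal R-g\|\le\epsilon_0$, we conclude that
$$\tfrac12\int\chi|\partial\alpha|^2d\mu\approx\int\chi\big(|\nabla\alpha|^2+|\alpha|^2\big)d\mu\ge\tfrac34.$$
Choosing first $\epsilon_1$ and then $\epsilon_0$ small contradicts $\|\partial\alpha\|<1$. ∎

Let $\Lambda(t)$ be the infimum of $\max|\beta|^2$ over all potentials at time $t$.

**Proposition 4.** *For $t^*\ge s\ge0$,*
$$\Lambda(t^*)\le Ce^{-(t^*-s)}\Lambda(s)+CB(s).\tag{18}$$
*In particular, $\Lambda\le C$.*

*Proof.* For $t^*\le s+2$ this follows from (5). Otherwise, let $N(t)$ be the minimum of $\|\beta\|^2$ over potentials at time $t$. By elliptic theory, the minimizer $\beta$ is smooth, depends smoothly on $t$, and is orthogonal to $\partial$-exact forms.

Using its evolution as a competitor at later times, we get from (5)
$$N'\le N-\int e(\beta)\,d\mu.$$
At a good time, either $\int e(\beta)d\mu\ge2N$, or $N\le B(s)$ by Lemma 3. In both cases $N'\le-N+2B(s)$. At all other times $N'\le N$, and these times have bounded total measure by (15). Hence
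$$N(t^*-1)\le Ce^{-(t^*-s)}\Lambda(s)+CB(s).$$
Now evolve the minimizer from time $t^*-1$ to time $t^*$. By (5) and Proposition 2,
$$\Lambda(t^*)\le e\max P_{t^*-1,t^*}|\beta|^2\le CN(t^*-1).\qquad∎$$

## 5. Perelman-type estimates and exponential decay

For $s\ge0$, choose a potential at time $s$ with $|\beta|^2\le\Lambda(s)+e^{-s}$, and evolve it on $[s,s+8]$. Normalize $v$ so that $\nu=e^{-v}m$ is a probability measure.

The next result extends Perelman's estimates [SeT]. Harnack inequalities were used to prove them in the Kähler case by Jian–Song–Tian [JST].

**Proposition 5.** *On $[s+3,s+8]$ we have $|v|+|\partial v|\le C$. At all times, $|r|+|\xi|+|\dot u|\le C$.*

*Proof.* **Step 1: the constant $c(t)$.** The trace of (11) is
$$r+|\xi|^2=n-\Delta v-2\operatorname{Re}D\beta.\tag{19}$$
Integrating against $\nu$ and using (2), we get
$$\mathcal F(\nu)=\int(r+|\partial v|^2)d\nu=n+\int\big(\operatorname{Re}\langle\partial v,\xi\rangle-|\xi|^2-2\operatorname{Re}\langle\beta,\partial v-\xi\rangle\big)d\nu.\tag{20}$$
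Since $r\ge-C$ and $|\beta|\le C$, this bounds $\int(|\partial v|^2+|\xi|^2)d\nu$, and hence $\mathcal F(\nu)$. By Lemma 1 and $\mathcal N\le C$, it follows that $|\mathcal W(\nu)|\le C$. Applying (8) to $w=e^{-v}$ gives
$$c(t)=n-\mathcal W(\nu)-\int\phi\,d\nu.\tag{21}$$
So $|c|\le C$.

**Step 2: the function $v$.** By (11),
$$v(t+1)=e\,P_{t,t+1}v(t)+O(1).$$
If $\mu$ is a heat kernel of lag $1$, Jensen's inequality and Lemma 1 give $\int(v+\phi)d\mu\ge\mathcal N(\mu)\ge-C$. Hence $v\ge-C$ from time $s+1$ on.

The normalization gives $\min v\le\log m(M)\le C$. So Proposition 2 yields $v\le C$ from time $s+2$ on. Duhamel's formula and the Lipschitz bound after (13) then give $|\partial v|\le C$ from time $s+3$ on.

**Step 3: $r$ and $\xi$.** Put $a=\beta+\frac12\partial v$ and $\zeta=\xi-a$. The form $a$ is bounded on $[s+3,s+8]$. By (5), (9) and (11),
$$\dot a=La+a+\partial\phi,\qquad\rho-\omega=E\zeta,\qquad\dot\zeta=L\zeta+\zeta+\gamma(E\zeta).$$
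Then (3) gives
$$\square|a|^2\le-e(a)+C(1+|\partial\phi|),\qquad\square|\zeta|^2=|\zeta|^2-|\nabla\zeta|^2-|(\bar\partial\zeta)^*-\tau\zeta|^2.$$
In (10), substitute $\nabla\xi=\nabla\zeta+\nabla a$ and
$$\rho-\bar\partial\xi-\tau\xi=\omega+\big((\bar\partial\zeta)^*-\tau\zeta\big)-(\bar\partial a+\tau a).$$
This yields $\square(r+3|\zeta|^2)\le3e(a)+3|\zeta|^2+C$. On the other hand, (19) can be rewritten as
$$r+|\zeta|^2=n+|a|^2+2\operatorname{Re}\langle a,\partial\phi\rangle-2\operatorname{Re}\operatorname{tr}(\bar\partial a+\tau a).$$

Let $Z=r+3|\zeta|^2+4|a|^2+(C_0-\phi)^2$ and $X=(e(a)+|\partial\phi|^2)^{1/2}$. The formulas above, together with (6) and $r\ge-C$, give
$$|Z|\le C(1+X),\qquad\square Z\le-X^2+C(1+X)\le C-C^{-1}Z^2.$$
By the maximum principle, $Z\le C$ from time $s+4$ on. As $s$ is arbitrary, $r$ and $\xi$ are bounded at all times. So is $\dot u$, by (7). ∎

By (8) and $|r|\le C$, the integral $\int w\,dm$ of a nonnegative heat solution changes by a bounded factor in unit time. Also $C^{-1}\le m(M)\le C$; the lower bound follows from Lemma 1 and $\mathcal N\le\log\operatorname{Vol}$. Proposition 2 therefore gives
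$$C^{-1}dV\le\mu_t\le C\,dV\qquad(t\ge1)\tag{22}$$
for heat kernels of lag $1$. By averaging, (22) holds for every conjugate flow that extends to time $t+1$. With (12), it follows that $dV$ satisfies a uniform Poincaré inequality.

**Proposition 6.** *We have $\Lambda(t)+B(t)\le Ce^{-\delta t}$.*

*Proof.* Put $Y(s)=\sup_{t\ge s}(\Lambda+B)$, and let $s\ge1$. Since $b=\partial\beta$ for every potential $\beta$, integration by parts and (4) give
$$\int|b|^2dV\le C\int|\beta||T|(1+|b|)\,dV.$$
By (4) and (22), it follows that for $t\ge s$
$$B(t+1)\le C\Lambda(t)^{1/2}\Big(\int|T|^2dV\Big)^{1/2},\qquad\int_s^\infty\!\!\int|T|^2dV\,dt\le CB(s).$$
Choose $t\in[s,s+\ell]$ minimizing $\int|T|^2dV$. This gives $B(s+\ell+1)\le C\ell^{-1/2}Y(s)$. Then (18) gives
$$Y(s+2\ell+1)\le C(e^{-\ell}+\ell^{-1/2})Y(s)\le\tfrac12Y(s)$$
for a fixed large $\ell$. ∎

**Proof of Theorem A(1).** Regard $h_t=e^{-f}\Omega=e^{-v-2\phi}dV$ as a metric on $K_M^{-1}$. Its curvature is $\hat\omega+i\partial\bar\partial f$. Now apply Propositions 5 and 6. ∎

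We need two further consequences.

First, Proposition 2 implies that the oscillation of a heat solution decays exponentially. By (4), $0\le\phi(t)-P_{s,t}\phi(s)\le B(s)/2$. Hence $\phi$ converges exponentially to a constant. *From now on we subtract this constant from $\phi$*, which does not affect the identities above. Using (22), and (6) with $C_0$ replaced by $\sup_{M\times[t,\infty)}|\phi|$, we obtain
$$|\phi(t)|+\int_t^\infty\!\!\int(|T|^2+|\partial\phi|^2)\,dV\,dt'\le Ce^{-\delta t}.\tag{23}$$

Second, the potentials can be glued. Let $(\beta_k,v_k)$ be the pair constructed above for the integer $s=k\ge1$. On $[k+4,k+8]$, the function $z=v_k-v_{k+1}$ and its gradient are bounded, and
$$\Delta z=2\operatorname{Re}D(\beta_{k+1}-\beta_k),\qquad\square z=z+\text{const}(t).$$
Multiply the first equation by $z$ and use (2), Proposition 6 and (23). We find that $\int|\partial z|^2dV\le Ce^{-\delta k}$ at some time in $[k+4,k+5]$. The Poincaré inequality, the second equation and (22) then give $\operatorname{osc}z\le Ce^{-\delta k}$ on $[k+6,k+8]$. By the normalization, $z$ vanishes somewhere at each time.

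Define $(\beta,v)=(\beta_k,v_k)$ on $[k+7,k+8)$. This gives a piecewise smooth family for $t\ge8$ such that
$$|\beta|\le Ce^{-\delta t},\qquad|v|+|\partial v|\le C,\qquad\text{the jump of }v\text{ at time }k\text{ is }O(e^{-\delta k}).\tag{24}$$

## 6. The entropy reaches the Kähler supremum

Write $\operatorname{MA}(f)=(\hat\omega+i\partial\bar\partial f)^n/n!$. Let $\omega'=\hat\omega+i\partial\bar\partial f_0$ be a Kähler metric, with $f_0$ normalized so that $\nu'=e^{-f_0}\Omega$ has mass $1$. Put
$$\mathcal H(\omega')=\int\log\frac{\nu'}{\operatorname{MA}(f_0)}\,d\nu'.$$
Up to normalization this is the $H$-functional, whose critical points are exactly the Kähler–Ricci solitons [He].

The Kähler–Ricci flow minimizes $\mathcal H$ [DS]. We need a version of this fact for functions that need not be plurisubharmonic. The proof combines Darvas' envelope techniques [Da] with the idea behind Lempert's principle of least action [Le].

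**Lemma 7.** *Let $f_t$, $0\le t\le t_1$, be a piecewise smooth path in $C^\infty(M,\mathbb R)$ that starts at $f_0$ and has only upward jumps. Put*
$$A=\frac1{t_1}\int_0^{t_1}\!\!\int_{M_t}e^{-\dot f_t}\operatorname{MA}(f_t)\,dt,\qquad M_t=\{\hat\omega+i\partial\bar\partial f_t\ge0\}.$$
*Then $\log\int e^{-f_{t_1}}\Omega\le t_1(\mathcal H(\omega')+\log A)$.*

*Proof.* Let $\mathcal E$ be the Monge–Ampère energy, with $d\mathcal E=\operatorname{MA}$. On bounded $\hat\omega$-plurisubharmonic functions it is increasing, concave, and affine along weak geodesics [Da].

Fix $\lambda\in\mathbb R$ and put $k_t=f_t-\lambda t$. Let $p_t$ be the largest $\hat\omega$-plurisubharmonic function below $\min(f_0,k_t)$. Then $\{p_t=k_t\}\subset M_t$, and by [Da]
$$\operatorname{MA}(p_t)\le\mathbf 1_{p_t=f_0}\operatorname{MA}(f_0)+\mathbf 1_{p_t=k_t}\operatorname{MA}(f_t).$$
On $\{p_t=f_0\}$ we have $p_t\ge p_{t-\epsilon}$. So concavity gives
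$$\mathcal E(p_t)-\mathcal E(p_{t-\epsilon})\ge\int(p_t-p_{t-\epsilon})\operatorname{MA}(p_t)\ge-\int_{M_t}(k_{t-\epsilon}-k_t)_+\operatorname{MA}(f_t).$$
The function $\mathcal E(p_t)$ is piecewise Lipschitz with upward jumps. Hence
$$\mathcal E(f_0)-\mathcal E(p_{t_1})\le\int_0^{t_1}\!\!\int_{M_t}(\lambda-\dot f_t)_+\operatorname{MA}(f_t)\,dt.$$

Let $\psi_t$, $0\le t\le t_1$, be the weak geodesic from $f_0$ to the $\hat\omega$-plurisubharmonic envelope of $f_{t_1}$. Its initial velocity $\dot\psi$ is bounded. By the comparison principle, the weak geodesic from $f_0$ to $p_{t_1}$ lies below both $f_0$ and $\psi_t-\lambda t$. Since $\mathcal E$ is concave, and affine along this geodesic,
$$t_1\int(\lambda-\dot\psi)_+\operatorname{MA}(f_0)\le\mathcal E(f_0)-\mathcal E(p_{t_1}).$$
Combine the last two inequalities and integrate against $e^{-\lambda}d\lambda$. As $\int(\lambda-x)_+e^{-\lambda}d\lambda=e^{-x}$, we get
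$$\int e^{-\dot\psi}\operatorname{MA}(f_0)\le A.$$

By Berndtsson's theorem [Be], $t\mapsto\log\int e^{-\psi_t}\Omega$ is concave. With $\psi_{t_1}\le f_{t_1}$ and Jensen's inequality, this gives
$$\log\int e^{-f_{t_1}}\Omega\le-t_1\int\dot\psi\,d\nu'\le t_1\Big(\mathcal H(\omega')+\log\int e^{-\dot\psi}\operatorname{MA}(f_0)\Big).\qquad∎$$

**Proposition 8.** *For every Kähler metric $\omega'\in2\pi c_1$ and every $t^*\ge10$,*
$$\mathcal W(\nu_{t^*})\ge n-\mathcal H(\omega')-C(\omega')\,(t^*)^{-1/4}.$$

*Proof.* **Step 1: a time-averaged bound.** Consider the path $f_t$ that equals $f_0$ for $t<8$ and
$$v-u-\int_8^tc+j(t)\qquad\text{for }t\ge8.$$
By (24), we can choose a bounded piecewise constant function $j$ so that all jumps are upward.

For $t>8$, (5) gives $\dot f_t=v+2\phi-\operatorname{tr}E\beta$, and $\hat\omega+i\partial\bar\partial f_t=\omega-E\beta$. On $M_t$, the inequality $x\le e^{x-1}$ for the eigenvalues gives $\operatorname{MA}(f_t)\le e^{-\operatorname{tr}E\beta}dV$. Hence
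$$e^{-\dot f_t}\operatorname{MA}(f_t)\le e^{-\phi}\nu_t.$$
By (23), $A\le1+C/t_1$. Also $\log\int e^{-f_{t_1}}\Omega=\int_8^{t_1}c+O(1)$. Lemma 7 and (21) now give
$$\int_8^{t_1}\mathcal W(\nu_t)\,dt\ge t_1(n-\mathcal H(\omega'))-C(\omega').\tag{25}$$

**Step 2: comparison with a conjugate flow.** Let $\mu_t=e^{-q}dV$ be the conjugate flow with $\mu_{t^*}=\nu_{t^*}$. For $8\le t\le t^*-1$, the function $q$ is bounded by (22). Put
$$\epsilon(t)^2=e^{-\delta t}+\int\big(|\mathcal R-g|^2+|T|^2+|\partial\phi|^2\big)dV,$$
with $\delta$ so small that $|\beta|+|\phi|\le C\epsilon$. By (15), $\int_8^{t^*-1}\epsilon^2dt\le C$. We claim that
$$|\mathcal W(\mu_t)-\mathcal W(\nu_t)|\le C\epsilon(t)^{1/2}.\tag{26}$$
Both entropies are bounded, so we may assume $\epsilon\le1$.

The identity $\mathcal F=\mathcal T+\frac12\int\operatorname{tr}\mathcal R\,d\mu$ gives $\mathcal F(\mu_t)=n+O(\epsilon)$. Equation (20) gives $\mathcal F(\nu_t)=n+O(\epsilon)$.

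To compare the $\mathcal N$ terms, note that
$$\tfrac12\operatorname{tr}\mathcal R=r-\tfrac12|T|^2+|\partial\phi|^2+\tfrac12\Delta_g(q-2\phi).$$
By (19), the bounded function $z=q-v-2\phi$ therefore satisfies
$$\tfrac12\Delta_gz=\tfrac12\operatorname{tr}(\mathcal R-g)+2\operatorname{Re}D\beta+O(|T|+|T|^2+|\partial\phi|^2).$$
Multiplying by $z$ and using (2) gives $\int|dz|^2dV\le C\epsilon$. The Poincaré inequality and the identity $\int e^{-z-\phi}d\nu=1$ then give $\|z\|_{L^2(dV)}\le C\epsilon^{1/2}$. Since $q$ and $v$ are bounded, $|\mathcal N(\mu_t)-\mathcal N(\nu_t)|\le C\epsilon^{1/2}$. This proves (26).

**Step 3.** By (14), Proposition 6 and (26),
$$\mathcal W(\nu_{t^*})\ge\mathcal W(\mu_t)-\tfrac12B(t)\ge\mathcal W(\nu_t)-C\epsilon(t)^{1/2}-Ce^{-\delta t}.$$
Average over $t\in[8,t^*-1]$, and use (25) and Hölder's inequality. ∎

## 7. Convergence

Assume that $\omega_S$ exists. Let $\operatorname{dist}(\omega,\omega')$ be the least $a$ with $e^{-a}\omega'\le\omega\le e^a\omega'$. Let $d(\omega)$ be the distance from $\omega$ to the orbit $\operatorname{Aut}^0(M)\cdot\omega_S$.

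**Lemma 9.** *Let $\omega^i_t$ be flows with initial data in $\mathcal K$. Suppose $t_i\to\infty$ and $d(\omega^i_{t_i})\le1$. Then, after passing to a subsequence and pulling back by elements of $\operatorname{Aut}^0(M)$, we have $\omega^i_{t_i}\to\omega_S$ in $C^\infty$.*

*Proof.* Pull back each flow, together with $b,\phi,\beta,v$, so that $\operatorname{dist}(\omega^i_{t_i},\omega_S)\le2$. This preserves (11) and our estimates. Define $u$ for the pulled-back flow using the fixed $\Omega$, so that (7) still holds.

The function $u$ is bounded at time $t_i$. By Proposition 5, it is bounded on $[t_i-2,t_i]$. The Schwarz lemma for pluriclosed flow [S1, S4] states that
$$\square\log\operatorname{tr}\hat\omega\le C\operatorname{tr}\hat\omega.$$
Using (7), apply the maximum principle to $(t-t_i+2)\log\operatorname{tr}\hat\omega+Au$ with $A$ large. This bounds $\operatorname{tr}\hat\omega$ on $[t_i-1,t_i]$. Since the volume form is bounded, $C^{-1}\hat\omega\le\omega\le C\hat\omega$ there.

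The Jordan–Streets estimate [JS, Theorem 4.2] says that such a two-sided bound, together with a bound for $|b|$, gives interior bounds for all derivatives of $\omega$. The constants do not depend on the initial data. So a subsequence of $\omega^i_{t_i}$ converges smoothly to a metric $\omega_\infty$.

By (23), (24) and parabolic regularity, we may assume that $\phi\to0$ smoothly, and that $\beta\to0$ and $v\to v_\infty$ uniformly. Then (11) gives
$$\omega_\infty=-i\partial\bar\partial\log\omega_\infty^n+i\partial\bar\partial v_\infty$$
as currents. So $\omega_\infty$ is a Kähler metric in $2\pi c_1$, and $\xi\to0$. By (20),
$$\mathcal W(\nu^i_{t_i})\to n+\int v_\infty e^{-v_\infty}dV_\infty=n-\mathcal H(\omega_\infty).$$
By Proposition 8, $\omega_\infty$ minimizes $\mathcal H$, so it is a soliton. Solitons are unique modulo $\operatorname{Aut}^0(M)$ [TZ1]. ∎

**Proof of Theorem A(2).** As in [TZ2], we connect the initial metric to the soliton. Enlarge $\mathcal K$ by adding the line segments from its points to $\omega_S$. It is then a compact connected set of pluriclosed metrics in $2\pi c_1$.

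By Lemma 9, there is $t_0$ such that $d(\omega_t)\ne1$ for all $t\ge t_0$ and all $\omega_0\in\mathcal K$. The function $d(\omega_t)$ is continuous on the connected set $\mathcal K\times[t_0,\infty)$, and it vanishes when $\omega_0=\omega_S$. So it is less than $1$ on the whole set. Lemma 9 now gives smooth convergence modulo automorphisms, uniformly on $\mathcal K$. ∎

**Proof of Theorem A(3).** By part 2, the flow has bounded geometry to all orders, and $\partial_t\omega\to0$ in every $C^k(g_t)$. Parabolic estimates show that, in every $C^k(g_t)$, the function $v$ is bounded and $\beta,\phi=O(e^{-\delta t})$.

Put $y(t)=\operatorname{osc}v(t)$. We claim that for some fixed $\ell$ and all large $t$,
$$y(t+\ell)\le\tfrac12y(t)+e^{-\delta t/2}.\tag{27}$$
By (11), (23) and (24), for $0\le s\le\ell$,
$$v(t+s)=e^sP_{t,t+s}v(t)+\text{const}+O_\ell(e^{-\delta t}).$$
Suppose that (27) fails at times $t_i\to\infty$, possibly along different flows. Then $e^{-\delta t_i}/y(t_i)\to0$. Pull back by automorphisms, subtract constants and pass to a subsequence. The functions $v(t_i+s)/y(t_i)$ converge, for $0<s\le\ell$, to a solution of
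$$\partial_sw=\Delta_{KE}w+w,\qquad\operatorname{osc}w(s)\le e^s,\qquad\operatorname{osc}w(\ell)\ge\tfrac12.$$

For large $t$, the form $\omega-E\beta$ is a Kähler metric with Ricci potential $v+O(e^{-\delta t})$. The Futaki invariant vanishes, so in the limit
$$\int w\operatorname{div}X\,dV_{KE}=0$$
for every holomorphic vector field $X$. By Matsushima's theorem, the nonzero eigenvalues of $-\Delta_{KE}$ are at least $1$, and the $1$-eigenspace consists of the functions $\operatorname{div}X$. Hence $\operatorname{osc}w(\ell)\le Ce^{-\lambda\ell}$, with $C$ and $\lambda>0$ independent of $\ell$. For large $\ell$ this is a contradiction, which proves (27).

So $y$ decays exponentially. By interpolation,
$$\partial_t\omega=i\partial\bar\partial v+E\beta-E\xi$$
decays exponentially in every $C^k(g_t)$. Integrating in time proves the claim, uniformly on $\mathcal K$. ∎

## 8. Generalized Kähler structures

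Let $(g,I,J)$ be a generalized Kähler structure on a Kähler–Einstein Fano manifold $(M,I)$, with $[\omega_I]=2\pi\lambda c_1$. Let $g_t$ solve (1) with $g_0=g/\lambda$. By [ST2], $(g_t,I,J_t)$ is generalized Kähler, where
$$J_t=\Phi_t^*J,\qquad\dot\Phi_t=d\Phi_t(Y_t),\qquad\Phi_0=\mathrm{id},\qquad Y_t=\tfrac12(\theta_{J_t}-\theta_I)^\sharp.$$

The tensor $J_t$ is parallel for a metric connection with torsion $\pm H$, so all its derivatives are bounded. Both Lee forms are contractions of $H$. By Theorem A(3), $Y_t$ therefore decays exponentially in every $C^k$.

It follows that $\Phi_t$ converges smoothly to a diffeomorphism $\Phi_\infty$, and that $J_\infty=\Phi_\infty^*J$ is parallel for the limiting Kähler–Einstein metric.

**Proof of Theorem B(1).** Parallel two-forms are harmonic. If $b_2=1$, this forces $J_\infty=\pm I$. Take $\Psi=\Phi_\infty^{-1}$. ∎

Now let $n=2$ and $\sigma\neq0$. We recall Hitchin's construction [Hi, §§2–4], whose proof applies unchanged to a time-dependent metric.

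Let $h_s$, $0\le s\le\lambda$, be a continuous path of smooth Hermitian metrics on $K_M^{-1}$. The Hamiltonian vector field of $c_0\log\|\sigma\|^2_{h_s}$ with respect to $\operatorname{Re}\sigma^{-1}$ extends smoothly to $M$. Let $\Psi_s$ be its flow. For a suitable universal constant $c_0\ne0$, the data
$$\Psi_s^*I,\qquad\omega^s=\Big(\int_0^s\Psi_{s'}^*\Theta(h_{s'})\,ds'\Big)^{1,1}\tag{28}$$
define a generalized Kähler structure with Poisson tensor $\sigma$ whenever $\omega^s>0$. If $\Theta(h_0)>0$, this holds for all small $s>0$, and the structure lies in $\mathcal B_\sigma$.

**Proof of Theorem B(2).** Let $(g,I,J)\in\mathcal B_\sigma$, and put $s=\lambda e^{-t}$. The structures $(sg_t,I,J_t)$ form the unnormalized generalized Kähler–Ricci flow. This flow preserves $\sigma$ [GS], so by continuity they stay in $\mathcal B_\sigma$.

In particular, $J_\infty=I$ on the curve $\{\sigma=0\}$. Both tensors are parallel, so $J_\infty=I$ everywhere. Put $\Psi_s=\Phi_\infty^{-1}\Phi_t$. Then $\Psi_0=\mathrm{id}$ and $\Psi_s^*I=J_t$.

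Let $p=-\frac14\operatorname{tr}(IJ_t)$. We have $p>-1$ everywhere, since $p=-1$ could occur only where $\sigma=0$. By [AGG],
$$[I,J_t]^2=-4(1-p^2),$$
and $dp$ is a universal nonzero multiple of $[I,J_t](\theta_I-\theta_{J_t})$. So in the time variable $s$, the field $Y$ is a universal multiple of the Hamiltonian field of $\log\frac{1-p}{1+p}$. In particular, $\Psi_s$ preserves $\operatorname{Re}\sigma$.

The $J_t$-holomorphic bivector $\Psi_s^*\sigma$ thus has the same real part as $\sigma$. Its squared norm is proportional to $1-p^2$, so
$$\frac{1-p}{1+p}=\text{const}(s)\,\Psi_s^*\|\sigma\|^2_{h_s},\qquad h_s:=(\Psi_s)_*\big((1+p)^{-2}\|\cdot\|^2_{g_t}\big).$$
The $h_s$ are smooth metrics on $K_M^{-1}$. As $s\to0$, they converge smoothly to the metric $h_0$ induced by the Kähler–Einstein limit.

Hence $\Psi_s$ is the Hamiltonian flow of $c'\log\|\sigma\|^2_{h_s}$ for a constant $c'$. By [Hi, Proposition 2 and §4], the Hermitian form $s\omega_t$ is $c'/c_0$ times the form in (28). Both $s\omega_t$ and that form have Aeppli class $2\pi sc_1$, so $c'=c_0$. Taking $s=\lambda$ proves the first assertion.

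For the second, take a family in $\mathcal B_\sigma$ parametrized by a compact space. The convergence in Theorem A(3) is uniform on compact sets. So $h_s$ depends continuously on the parameter and on $s$, up to $s=0$.

First contract $s$ from $\lambda$ to a small common value $\epsilon$. Then replace $h_s$ by $h_s^{1-a}\hat h^{\,a}$ for $0\le a\le1$, where $\hat h$ is a fixed metric with curvature $\hat\omega$. For small $\epsilon$ and $s\le\epsilon$, all these curvature forms are uniformly positive, and all the flows $\Psi_s$ are uniformly $C^1$-close to the identity. So (28) stays positive throughout the homotopy.

At $a=1$ the family is constant. Since $\mathcal B_\sigma$ is nonempty by Hitchin's theorem, it is weakly contractible. ∎
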